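\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{proposition}[theorem]{PROPOSITION}
\newtheorem{corollary}[theorem]{COROLLARY}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{DEFINITION}
\newtheorem{remark}[theorem]{REMARK}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\mult}{mult}

\title[BI-LIPSCHITZ TRIVIALITY AND WHITNEY CONDITIONS]
{BI-LIPSCHITZ TRIVIALITY AND WHITNEY CONDITIONS\\ FOR FAMILIES OF SINGULAR THREEFOLDS}
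\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Topological triviality of a family of complex analytic germs does not imply
the Whitney conditions. We ask whether bi-Lipschitz triviality does. Positive
answers are known for curves and for normal surfaces, where the metric type of
a germ determines its polar multiplicities. In dimension three it does not
even determine the multiplicity. We prove that a bi-Lipschitz trivial family of
germs of dimension at most three is nevertheless Whitney equisingular, for
arbitrary singularities and arbitrary codimension. In particular the
multiplicity and the local Euler obstruction are constant in such a family.
In every dimension, we obtain the Whitney conditions along a submanifold of
codimension two on which the metric type is locally uniformly constant.
The proof controls limits of tangent hyperplanes through a constructible
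function which is a metric invariant and whose characteristic cycle is
effective.
\end{abstract}

\maketitle

\section{INTRODUCTION.}

Brian\c con and Speder \cite{BS} found a topologically trivial family of
surface singularities which does not satisfy the Whitney conditions. This
paper deals with the corresponding question for the metric type. Let
$X\subset\C^N\times\C$ be an analytic family of germs $(X_t,0)$ of pure
dimension $n$, with parameter axis $T=\{0\}\times\C$. Distances are those of
the ambient space. The family is \emph{bi-Lipschitz trivial} if there is a germ
of bi-Lipschitz homeomorphism $X_0\times T\to X$ which commutes with the
projection to $T$ and fixes $T$. The question is:
\begin{center}
\emph{Is every bi-Lipschitz trivial family Whitney equisingular?}
\end{center}

If the trivialization is the flow of a Lipschitz vector field, as in
Mostowski's theory \cite{Mo}, that vector field gives Verdier's inequality at
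once. A bi-Lipschitz homeomorphism gives no such control of tangent spaces.

The known results compare two fibres at a time. For curves they go back to
Pham and Teissier \cite{PT}. For normal surfaces, Neumann and Pichon \cite{NP}
recover the multiplicity and the geometry of the polar curve from the metric.
The multiplicity is a bi-Lipschitz invariant of all surface germs \cite{FFS}
and of hypersurfaces in $\C^4$ \cite{Sa2}. In any dimension it is preserved by
maps whose Lipschitz constants are close enough to $1$ \cite{Co}. For general
threefolds this approach is closed: Birbrair, Fernandes, Sampaio and Verbitsky
\cite{BFSV} found bi-Lipschitz equivalent three-dimensional cones with
different multiplicities. As far as we know, even the equimultiplicity of
bi-Lipschitz trivial families of threefolds was open.

We answer the question affirmatively for $n\le 3$. The singularities may be
non-isolated and non-normal, and $N$ is arbitrary. It is enough that the fibres
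over one sequence $t_k\to0$ be equivalent to $X_0$ with uniform constants.

In section 2 we attach to a degeneration of analytic sets a constructible
function $\sigma$ on its special fibre. It is the Euler characteristic of the
intersection cohomology of the Milnor fibres. Its topological description shows
that it is a metric invariant. Its expansion in local Euler obstructions
involves no cancellation, so it records every limit of tangent hyperplanes.
In section 3 we apply this to all the rescalings $t^{-q}X_t$, and we prove
(Theorem \ref{main}) that
\[
|\tau|\le c\,|x|\,|\xi|
\]
for every covector $(\xi,\tau)$ conormal to $X_\reg$ at a point $(x,t)$ near the
origin. The argument works in every dimension, except for the following
rigidity statement (Lemma \ref{cone}):
\begin{center}
\emph{A closed analytic subset of $\C^N$ of dimension at most three which is
bi-Lipschitz\\ homeomorphic to a complex cone is itself a cone, with the
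corresponding vertex.}
\end{center}
When the model cone is a linear space, this follows from a theorem of
Fernandes and Sampaio \cite{FS}, in any dimension.

In section 4 we treat the cones whose degree can be read from the homology of
the link, following Prill \cite{Pr} and \cite{FFS}. This gives the Whitney
conditions in codimension two, for sets of any dimension (Theorem \ref{codim2}).
In section 5 we prove the rigidity statement for threefolds. Vanishing cycles
show that the dual variety is not a hypersurface, and this allows us to pass to
a hyperplane section, where the degree is again topological. In section 6 we
construct a Whitney stratification of $X$ having $T$ as a stratum
(Theorem \ref{strat}).

We do not settle the question for $n\ge4$. The only missing point is the
rigidity statement. A first case to understand would be that of a complex cone
with a bi-Lipschitz self-homeomorphism which moves the vertex: must it be a
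cylinder?

\section{THE LIPSCHITZ CONDITION AND THE WHITNEY CONDITIONS.}

Analytic sets are complex and reduced. A \emph{cone} is a non-empty algebraic
subset of some $\C^M$ which is invariant under multiplication by scalars. We
write $\BB_r(a)$ for the open ball of centre $a$ and radius $r$. Balls are
always taken inside the open sets on which our analytic sets are defined.
Homology and cohomology have integer coefficients unless we say otherwise.

\begin{definition}\label{defL}
A \emph{$(K,r)$-equivalence} from $(A,a)$ to $(B,b)$ is a $K$-bi-Lipschitz
homeomorphism, sending $a$ to $b$, from an open subset of $A$ containing
$A\cap\BB_r(a)$ onto an open subset of $B$ containing $B\cap\BB_r(b)$.
A collection of equivalences is \emph{uniform} if $K$ and $r>0$ can be chosen
the same for all of them.

A \emph{family of dimension $n$} is a closed analytic subset $X$ of a
neighbourhood of $0$ in $\C^N\times\C$, of pure dimension $n+1$, which contains
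the germ of $T=\{0\}\times\C$ and has no irreducible component on which the last
coordinate $t$ is constant. It satisfies \emph{condition} (L) if there are
non-zero $t_k\to0$ and uniform equivalences $h_k$ from $(X_0,0)$ to
$(X_{t_k},0)$.
\end{definition}

Inverses and compositions of uniform equivalences are uniform. Every
bi-Lipschitz trivial family satisfies (L). We now recall four known results.

\begin{theorem}[{\cite{Sa1}}]\label{smooth}
A germ of analytic set which is bi-Lipschitz homeomorphic to a smooth germ is
smooth.
\end{theorem}

Hence bi-Lipschitz homeomorphisms preserve regular parts and irreducible
components.

\begin{theorem}[{\cite{Mo}; see also \cite{Pa}}]\label{most}
Near each of its points, an analytic set has a finite analytic stratification,
compatible with any given analytic subset, with the following property. Every
tangent vector to a stratum extends, near its base point, to a Lipschitz vector
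field on the ambient space which is tangent to all the strata. The flows of
Lipschitz vector fields tangent to the strata preserve the strata.
\end{theorem}

We call this a \emph{Lipschitz stratification}. For small times the flows are
uniformly bi-Lipschitz.

For $A$ of pure dimension, let $M(A,z)$ be the sequence of multiplicities at $z$
of the general local polar varieties of $A$. Its first term is $\mult_zA$.

\begin{theorem}[{\cite{Te}, Chapter V; \cite{Ve}}]\label{teis}
Let $A$ have pure dimension, let $S\subset A$ be a submanifold and let $z\in S$.
The following are equivalent:
\begin{enumerate}
\item[i)] $(A_\reg\setminus S,\,S)$ satisfies the Whitney conditions $(a)$ and
$(b)$ at $z$;
\item[ii)] it satisfies Verdier's condition $(w)$ at $z$: there is a constant $c$
such that $|\xi(v)|\le c\,|\xi|\,|v|\,|y-y'|$ for all $y\in A_\reg$ and $y'\in S$
near $z$, all $\xi$ conormal to $A$ at $y$ and all $v\in T_{y'}S$;
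\item[iii)] $M(A,\cdot)$ is constant on $S$ near $z$.
\end{enumerate}
They hold outside a nowhere dense closed analytic subset of $S$.
\end{theorem}

Let $F$ be a constructible complex of $\Z$-modules on a complex manifold. Its
micro-support $\MS(F)$ is a union of closures of conormal bundles of connected
strata, for any Whitney stratification adapted to $F$. It is unchanged by
Verdier duality, and $\MS(\Z_A)$ contains the conormal bundle of $A_\reg$; see
\cite{KS}. We write $\phi_fF$ for the vanishing cycles of $F$ along a
holomorphic function $f$.

\begin{theorem}[{\cite{Ma}}]\label{massey}
The support of $\phi_fF$ is the set of points $x\in f^{-1}(0)$ such that
$(x,d_xf)\in\MS(F)$.
\end{theorem}

\section{THE SPECIALIZATION FUNCTION OF A DEGENERATION}

For an analytic set $A$ of pure dimension, put
\[
\iota_A(x)=\sum_i(-1)^i\dim IH^i\big(A\cap\BB_\varepsilon(x);\Q\big),
\qquad 0<\varepsilon\ll1 .
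\]
This constructible function is invariant under homeomorphisms \cite{GM}. The
intersection complex is perverse, so its characteristic cycle is effective, and
the index formula of \cite{BDK} gives
\begin{equation}\label{bdk}
\iota_A=\sum_Z(-1)^{\dim A-\dim Z}\,m_Z\Eu_Z,\qquad m_Z\ge0 .
\end{equation}
Here $Z$ runs over irreducible subvarieties, $\Eu_Z$ is the local Euler
obstruction, and $m_Z=1$ if $Z$ is a component of $A$.

We shall need a way of writing a constructible function $f$ on $A$ in terms of
closed sets, using only the topology. Put $F_0=A$, and let $F_{j+1}$ be the set
of points of $F_j$ at which $f|_{F_j}$ is not locally constant. For $c\in\Z$ put
$F_{j,c}=F_{j+1}\cup\{x\in F_j: f(x)=c\}$. We call the sets $F_j$ and $F_{j,c}$
the \emph{layers} of $f$. They are closed unions of strata of any Whitney
stratification adapted to $f$, hence analytic, and $F_{j+1}$ is nowhere dense in
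$F_j$. One has
\begin{equation}\label{layers}
f=\sum_{j,c}c\,\big(\mathbf 1_{F_{j,c}}-\mathbf 1_{F_{j+1}}\big).
\end{equation}

A \emph{degeneration} is a closed analytic subset $\cA$ of an open subset of
$\C^N\times\C$ with no irreducible component on which the last coordinate $s$ is
constant. The function $s$ is open on $\cA$. Hence the fibre $A_0$ is the limit
of the fibres $A_{s_k}$, for every sequence $s_k\to0$. The Milnor fibre at
$x\in A_0$ is $A_s\cap\BB_\varepsilon(x)$, with $0<|s|\ll\varepsilon\ll1$. By
\cite{Le}, if $\varepsilon<\varepsilon'$ are small and $s\neq0$ is small with
respect to $\varepsilon$, then
\begin{equation}\label{milnor}
A_s\cap\BB_\varepsilon(x)\hookrightarrow A_s\cap\BB_{\varepsilon'}(x)
\quad\text{is a homotopy equivalence.}
\end{equation}

Suppose that $\cA$ has pure dimension $n+1$. Near $x$, the fibres with $s\ne0$
are transversal to a Whitney stratification of $\cA$. Thus $\iota_{A_s}$ is the
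restriction of $\iota_\cA$, and the layers of $\iota_{A_s}$ are the fibres of the
layers of $\iota_\cA$.

\begin{definition}
The \emph{specialization function} of $\cA$ is the constructible function on
$A_0$ given by the weighted Euler characteristic
\[
\sigma_\cA(x)=\chi\big(A_s\cap\BB_\varepsilon(x);\,\iota_{A_s}\big),
\qquad 0<|s|\ll\varepsilon\ll1 .
\]
\end{definition}

\begin{lemma}\label{conormal}
Suppose that $\cA$ is defined near $\C^N\times\{0\}$ and that $\sigma_\cA$,
extended by zero, is invariant under multiplication by $\C^*$. Then there are
finitely many irreducible cones $W\subset\C^N$ such that every limit, as $s\to0$
with $s\neq 0$, of covectors conormal to $(A_s)_\reg$ lies in one of the conormal
varieties $T^*_W\C^N=\overline{T^*_{W_\reg}\C^N}$.
\end{lemma}

\begin{proof}
Write $\sigma_\cA=\sum_W(-1)^{n-\dim W}m_W\Eu_W$. By the specialization theorem
for characteristic cycles (\cite{Sab}, \cite{Gi}), the cycle
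$\sum m_W[T^*_W\C^N]$ is the limit of the cycles $\sum m_Z[T^*_Z\C^N]$ given by
\eqref{bdk} for $A_s$. These cycles are effective and contain the conormal
variety of $A_s$. So every limit of conormal covectors lies in some $T^*_W\C^N$
with $m_W\ne0$. The expansion in Euler obstructions is unique and locally
finite, and $\C^*$ is connected. Hence each such $W$ is a cone. They all contain
$0$, so there are finitely many.
\end{proof}

The limiting argument in the next lemma is the one used in \cite{Sa1} for
tangent cones. We say that maps $h_k$ \emph{converge} to $h$ if $x_k\to x$
implies $h_k(x_k)\to h(x)$, and likewise for the inverse maps.

\begin{lemma}\label{limit}
Let $\cA$, $\cB$ be degenerations of pure dimension and let $s_k,s_k'\to0$ be
non-zero. Let $h_k$ be $(K,r_k)$-equivalences from $(A_{s_k},a_k)$ to
$(B_{s'_k},b_k)$, where $a_k\to a\in A_0$, $b_k\to b\in B_0$ and $\inf r_k>0$.
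Then a subsequence of $h_k$ converges to a $K$-bi-Lipschitz homeomorphism $h$
from a neighbourhood of $a$ in $A_0$ onto a neighbourhood of $b$ in $B_0$, such
that:
\begin{enumerate}
\item[i)] the Milnor fibres at $x$ and at $h(x)$ have isomorphic homology;
\item[ii)] $\sigma_\cB(h(x))=\sigma_\cA(x)$.
\end{enumerate}
If $r_k\to\infty$, then $h$ maps all of $A_0$ onto $B_0$, and {\rm i)} and
{\rm ii)} hold everywhere.
\end{lemma}

\begin{proof}
Extend $h_k$ and $h_k^{-1}$ to $K$-Lipschitz maps of the ambient spaces, by
Kirszbraun's theorem, and apply the Arzel\`a--Ascoli theorem. Since
$A_{s_k}\to A_0$ and $B_{s_k'}\to B_0$, the two limits restrict to mutually
inverse maps as stated.

Fix $x$ and a small $\varepsilon$. Put $\varepsilon_i=(2K)^i\varepsilon$ and
\[
A^{(i)}=A_{s_k}\cap\BB_{\varepsilon_i}(x),\qquad
B^{(i)}=B_{s'_k}\cap\BB_{\varepsilon_i}(h(x)).
\]
For large $k$, the maps $h_k$ and $h_k^{-1}$ give a chain
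\[
A^{(0)}\longrightarrow B^{(1)}\longrightarrow A^{(2)}\longrightarrow B^{(3)} .
\]
The composition of two consecutive arrows is an inclusion, so it is a homotopy
equivalence by \eqref{milnor}. The middle arrow is therefore both surjective and
injective in homology. This proves i).

The homeomorphism $h_k$ carries each layer of $\iota_{A_{s_k}}$ to the
corresponding layer of $\iota_{B_{s_k'}}$. Property \eqref{milnor} also holds for
the layers of $\iota_\cA$ and $\iota_\cB$. The same chain shows that
corresponding layers have Milnor fibres with the same Euler characteristic. Now
ii) follows from \eqref{layers}.
\end{proof}

\begin{remark}\label{reduced}
If $\cA$ is a product $A_0\times\C$, then i) says that the Milnor fibres of
$\cB$ near $b$ are acyclic. This has two consequences. First, $\phi_s\Z_\cB=0$
near $b$, so $ds\notin\MS(\Z_\cB)$ there, by Theorem \ref{massey}. Second, the
divisor $s=0$ of $\cB$ has multiplicity one along each of its components near
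$b$. Indeed, this multiplicity is the number of connected components of the
Milnor fibre at a general point of the component.
\end{remark}

For a germ $(A,z)$ of pure dimension, the sets $s^{-1}(A-z)$ form a degeneration
whose special fibre is the tangent cone. We denote its specialization function
by $\sigma_{A,z}$.

\begin{proposition}\label{tangent}
\begin{enumerate}
\item[i)] The function $\sigma_{A,z}$ is invariant under $\C^*$. In particular its
non-empty layers are cones.
\item[ii)] If $(A,z)$ and $(A',z')$ are bi-Lipschitz homeomorphic, there is a
bi-Lipschitz homeomorphism of their tangent cones which fixes $0$ and carries
$\sigma_{A,z}$ to $\sigma_{A',z'}$.
\item[iii)] If $z$ lies on a stratum $S$ of a Lipschitz stratification of $A$,
then the tangent cone and $\sigma_{A,z}$ are invariant under translation by
$T_zS$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may take $z=z'=0$. Each statement is Lemma \ref{limit} with $r_k\to\infty$.
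For i), use multiplication by $\lambda$, which maps the fibre over $s$ to the
fibre over $s/\lambda$. For ii), use the maps $x\mapsto k\,g(x/k)$, where $g$ is
the given homeomorphism. For iii), let $\varphi_u$ be the flow of a Lipschitz
vector field $v$ tangent to the strata. The maps
$x\mapsto k\,\varphi_{1/k}(x/k)$ preserve $kA$ and converge to the translation
by $v(0)$, which can be any vector of $T_zS$.
\end{proof}

\section{THE THEOREM}

\begin{theorem}\label{main}
Let $X$ be a family of dimension $n\le3$ which satisfies {\rm (L)}. Then the pair
$(X_\reg\setminus T,\,T)$ satisfies Verdier's condition $(w)$, and hence the
Whitney conditions, at the origin.
\end{theorem}

Call a closed analytic subset $Y\subset\C^N$ a \emph{Lipschitz cone} if $0\in Y$
and there is a bi-Lipschitz homeomorphism from $Y$ onto a cone which sends $0$
to $0$. We call that cone a \emph{model} of $Y$. The restriction on $n$ in
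Theorem \ref{main} comes only from the following lemma, which is proved in
sections 4 and 5.

\begin{lemma}\label{cone}
A Lipschitz cone of dimension at most three is a cone.
\end{lemma}

Let $X$ be a family of any dimension. For positive integers $a,b$, the sets
$s^{-a}X_{s^b}$ with $s\neq0$ are the fibres of a degeneration defined near
$\C^N\times\{0\}$. We denote its specialization function by $\sigma^{a,b}$.

\begin{proposition}\label{criterion}
Let $X$ be a family of any dimension $n$ which satisfies {\rm (L)}.
\begin{enumerate}
\item[i)] Every non-empty layer of $\sigma^{a,b}$ is a Lipschitz cone, having as
a model the corresponding layer of $\sigma_{X_0,0}$.
\item[ii)] If these layers are cones for all $a,b$, then
$(X_\reg\setminus T,\,T)$ satisfies $(w)$ at the origin.
\end{enumerate}
\end{proposition}

\begin{proof}
i) Choose $s_k$ with $s_k^b=t_k$. The maps $x\mapsto s_k^{-a}h_k(s_k^ax)$ are
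$(K,r|s_k|^{-a})$-equivalences from $(s_k^{-a}X_0,0)$ to
$(s_k^{-a}X_{s_k^b},0)$. The degeneration $s^{-a}X_0$ has the same Milnor fibres
as $s^{-1}X_0$. So Lemma \ref{limit} gives a bi-Lipschitz homeomorphism of the
special fibres which fixes $0$ and carries $\sigma_{X_0,0}$ to $\sigma^{a,b}$.
It carries layers to layers.

ii) We may assume that $0<n<N$. By (L) and Remark \ref{reduced}, the covector
$dt$ is not a limit at the origin of covectors conormal to $X_\reg$. We shrink
$X$ so that this holds at all its points.

Write covectors on $\C^N\times\C$ as $(\xi,\tau)$. Let $\Gamma^\circ$ be the set
of points
\[
\big((x,t),[x],[\xi:\tau]\big)\in X\times\PP^{N-1}\times\check\PP^N
\]
with $(x,t)\in X_\reg$, $x\ne0$, $t\ne0$ and $(\xi,\tau)$ conormal to $X$ at
$(x,t)$. Its closure $\Gamma$ is analytic of pure dimension $N$ and proper over
$X$, and $\xi\ne0$ everywhere on $\Gamma$. Let $\Gamma_0$ be the fibre of
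$\Gamma$ over the origin. We claim that
\begin{equation}\label{dim}
\dim\Gamma_0\le N-2 .
\end{equation}

Each point of $\Gamma_0$ is the limit of a holomorphic arc in $\Gamma^\circ$.
After a change of parameter, the arc has the form
\[
t=s^b,\qquad x=s^a\,y(s),\qquad y(0)\ne0,\qquad \xi(0)\ne0 ,
\]
with $a,b>0$. Then $y(s)$ is a regular point of $s^{-a}X_{s^b}$, and $\xi(s)$ is
conormal to this set at $y(s)$. By hypothesis and \eqref{layers}, the function
$\sigma^{a,b}$ is invariant under $\C^*$. By Lemma \ref{conormal}, the pair
$(y(0),\xi(0))$ lies in the conormal variety of one of finitely many cones which
depend only on $(a,b)$. The conormal variety of a cone has dimension $N$, and it
is invariant under separate scalings of $y$ and of $\xi$. So its image in
$\PP^{N-1}\times\check\PP^{N-1}$ has dimension at most $N-2$.

It follows that the image of $\Gamma_0$ under $[\xi:\tau]\mapsto[\xi]$ lies in a
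countable union of varieties of dimension at most $N-2$. This map is finite on
$\Gamma_0$, because its fibres are compact analytic subsets of affine lines.
This proves \eqref{dim}.

We conclude as in Teissier's principle of specialization of integral dependence
\cite{Te}. Consider the open subset of $\Gamma$ on which the $i$-th homogeneous
coordinate of $[x]$ and the $j$-th homogeneous coordinate of $[\xi]$ are non-zero.
On it, consider the meromorphic function
\[
g=\frac{\tau}{x_i\,\xi_j}.
\]
It is holomorphic where $x\ne0$. It is locally bounded over the points $(0,t)$
with $t\ne0$ small, since $(w)$ holds at these points by Theorem \ref{teis}.
Thus on the normalization of $\Gamma$ it is holomorphic outside the inverse image
of $\Gamma_0$. That set has codimension at least two by \eqref{dim}, so $g$ is
holomorphic everywhere on the normalization. Since $\Gamma_0$ is compact, we get
\begin{equation}\label{w}
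|\tau|\le c\,|x|\,|\xi|
\end{equation}
over a neighbourhood of the origin. This is condition $(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (assuming Lemma \ref{cone})]
By Proposition \ref{criterion} i), the non-empty layers of $\sigma^{a,b}$ are
Lipschitz cones of dimension at most three. They are cones by Lemma \ref{cone},
and Proposition \ref{criterion} ii) applies.
\end{proof}

\section{THE CASE OF CODIMENSION TWO}

The irreducible components of a Lipschitz cone are Lipschitz cones, by Theorem
\ref{smooth}. So let $Y$ be an irreducible Lipschitz cone of dimension $n\ge1$,
with model $C$. The volume of $Y\cap\BB_R(0)$ is $O(R^{2n})$, so $Y$ is algebraic
by Stoll's theorem \cite{St}. Consider the two degenerations
\[
\cY^0:\ s^{-1}Y,\qquad\qquad \cY^\infty:\ sY .
\]
Their special fibres are the tangent cone $C_0$ at the origin and the cone at
infinity $C_\infty$. All their other fibres are bi-Lipschitz homeomorphic to $C$,
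with one constant and with $0$ going to $0$. Lemma \ref{limit} and Remark
\ref{reduced} give the following.

\begin{lemma}\label{twocones}
The pointed sets $(C_0,0)$ and $(C_\infty,0)$ are bi-Lipschitz homeomorphic to
$(C,0)$, and in particular irreducible. All the Milnor fibres of $\cY^0$ and
$\cY^\infty$ are acyclic, and
\[
\mult_0Y=\deg C_0,\qquad \deg Y=\deg C_\infty .
\]
\end{lemma}

An irreducible variety whose degree equals its multiplicity at a point is a cone
with vertex at that point. So $Y$ is a cone as soon as $\deg C_0=\deg C_\infty$.
The next lemma is a variant of the arguments of \cite{Pr} and \cite{FFS}.

\begin{lemma}\label{gysin}
Let $C$ be an irreducible cone of dimension $n\ge2$, with link $\Sigma$. Suppose
that $\widetilde H_i(\Sigma)=0$ for $i\le2n-4$, which is always true if $n=2$.
Then the torsion subgroup of $H_{2n-3}(\Sigma)$ has order $\deg C$.
\end{lemma}

\begin{proof}
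Let $P$ be the projectivization of $C$ and $\eta$ the hyperplane class. The Gysin
sequence is
\[
H^{i-2}(P)\xrightarrow{\ \eta\ }H^i(P)\longrightarrow H^i(\Sigma)
\longrightarrow H^{i-1}(P).
\]
The first arrow is onto for $0<i\le2n-4$. Hence $H^{2n-5}(P)=0$, and $\eta^{n-2}$
generates $H^{2n-4}(P)$. Therefore $H^{2n-3}(P)$ injects into $H^{2n-3}(\Sigma)$,
which is torsion free because $H_{2n-4}(\Sigma)$ is free. Since $P$ is
irreducible, $H^{2n-2}(P)=\Z$, and we obtain an exact sequence
\[
0\longrightarrow\Z/(\deg C)\longrightarrow H^{2n-2}(\Sigma)\longrightarrow
H^{2n-3}(P).
\]
So $\Z/(\deg C)$ is the torsion of $H^{2n-2}(\Sigma)$, which is isomorphic to the
torsion of $H_{2n-3}(\Sigma)$.
\end{proof}

\begin{proposition}\label{small}
An irreducible Lipschitz cone with a model $\C^k\times C'$, where $C'$ is a cone
of dimension at most two, is a cone.
\end{proposition}

\begin{proof}
Let $n$ be the dimension. The case $n=0$ is trivial. If $n=1$, both $C_0$ and
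$C_\infty$ are lines. Let $n\ge2$. If $\dim C'\le1$, the model is a linear space.
If $\dim C'=2$, its link is the $(2n-4)$-fold suspension of a connected space.
In both cases $\widetilde H_i(\Sigma)=0$ for $i\le 2n-4$. By Lemma
\ref{twocones} the links of $C_0$ and $C_\infty$ have the homology of $\Sigma$,
so Lemma \ref{gysin} gives $\deg C_0=\deg C_\infty$.
\end{proof}

\begin{definition}
An analytic set $A$ is \emph{homogeneous along} a subset $S$ \emph{at} $z\in S$ if
there are uniform equivalences from $(A,z)$ to $(A,z')$ for all $z'\in S$ near
$z$.
\end{definition}

For example, this holds if the pair $(A,S)$ is bi-Lipschitz homeomorphic near $z$
to a product $(A'\times S,\{a'\}\times S)$. No holomorphic retraction onto $S$
needs to be preserved.

\begin{theorem}\label{codim2}
Let $A$ be an analytic set of any pure dimension $n$, and let $S\subset A$ be a
submanifold of dimension at least $n-2$. If $A$ is homogeneous along $S$ at every
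point of $S$, then $(A_\reg\setminus S,\,S)$ satisfies the Whitney conditions.
\end{theorem}

\begin{proof}
We may assume that $S$ is connected and of positive dimension. Then all the germs
$(A,z)$, $z\in S$, are bi-Lipschitz homeomorphic. By Theorem \ref{most} there is
a point $z_1\in S$ near which $S$ is a stratum of a Lipschitz stratification. By
Proposition \ref{tangent} i) and iii), each irreducible component of a layer of
$\sigma_{A,z_1}$ has the form $T_{z_1}S\times C'$ with $\dim C'\le2$.

Let $\gamma$ be a germ of holomorphic embedding of $(\C,0)$ in $S$. The family
$X_t=A-\gamma(t)$ satisfies (L). By Proposition \ref{criterion} i) and
Proposition \ref{tangent} ii), each component of a layer of $\sigma^{a,b}$ is a
Lipschitz cone with a model of the above form. It is a cone by Proposition
\ref{small}. So \eqref{w} holds for $X$.

The covectors conormal to $X$ at $(y-\gamma(t),t)$ are the pairs
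$\big(\xi,\xi(\gamma'(t))\big)$, with $\xi$ conormal to $A$ at $y$. Thus
\eqref{w} reads
\[
|\xi(\gamma'(t))|\le c\,|y-\gamma(t)|\,|\xi| ,
\]
which is condition $(w)$ for $A$ along the curve $\gamma$. By Theorem \ref{teis},
$M(A,\cdot)$ is locally constant on every smooth curve in $S$, hence constant on
$S$. A second application of Theorem \ref{teis} ends the proof.
\end{proof}

To use this theorem we need an intrinsic filtration. Let $A$ be an analytic set
of dimension $n$ and put $A^n=A$. Given $A^i$, call $z\in A^i$ \emph{good} if
$A^i$ is a complex manifold of dimension $i$ near $z$ and $A$ is homogeneous along
$A^i$ at $z$. Let $A^{i-1}$ be the set of points of $A^i$ which are not good.

\begin{lemma}\label{filtration}
Each $A^i$ is a closed analytic subset of $A$ of dimension at most $i$. These
subsets are preserved by bi-Lipschitz homeomorphisms between open subsets of
analytic sets.
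\end{lemma}

\begin{proof}
We use descending induction on $i$. The good points form an open subset of $A^i$,
so $A^{i-1}$ is closed. It is preserved by bi-Lipschitz homeomorphisms, by the
induction hypothesis and Theorem \ref{smooth}. Take locally a Lipschitz
stratification of $A$ compatible with $A^i$. The flows of Theorem \ref{most} act
locally transitively on each stratum, by uniform equivalences. Hence $A^{i-1}$ is
a union of connected strata, and the strata of dimension $i$ in $A^i$ consist of
good points. So $A^{i-1}$ is a closed union of strata of dimension less than $i$.
\end{proof}

\section{PROOF OF LEMMA \ref{cone}}

By Proposition \ref{small}, every Lipschitz cone of dimension at most two is a
cone. So let $Y\subset\C^N$ be an irreducible Lipschitz cone of dimension three,
with $N\ge4$. Let $V\subset\PP^N$ be its closure, $H_\infty$ the hyperplane at
infinity and $o\in V$ the origin. We must prove that $\deg V=\mult_oV$.

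We say that a hyperplane $H$ is \emph{non-characteristic} if no non-zero covector
conormal to $H$ belongs to $\MS(\Z_V)$. Such hyperplanes form a Zariski open
subset of $\check\PP^N$.

\begin{lemma}\label{ss}
The hyperplane $H_\infty$ is non-characteristic. Every irreducible component of
$\MS(\Z_V)$ is the conormal variety either of $V$ or of the closure of a cone.
\end{lemma}

\begin{proof}
The total space $\cY^\infty\subset\C^{N+1}$ is the affine cone over $V$, and $s=0$
is the equation of $H_\infty$. By Lemma \ref{twocones} and Theorem \ref{massey},
$ds\notin\MS(\Z_{\cY^\infty})$ along $s=0$. This is the first statement. It implies
that no component of $\MS(\Z_V)$ is the conormal variety of a subvariety of
$H_\infty$.

It remains to find a Whitney stratification of $Y$ whose strata of dimension less
than three are invariant under $\C^*$. Let $C$ be a model of $Y$. By Lemma
\ref{filtration}, the non-empty sets $C^i$ are cones, and they are models for the
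$Y^i$. Hence $Y^2$, $Y^1$ and $Y^0$ are cones or empty. Stratify $Y$ by $\{0\}$
and the sets $Y^i\setminus(Y^{i-1}\cup\{0\})$, $i=1,2,3$. The open stratum
satisfies the Whitney conditions over the strata of dimension one and two, by
Theorem \ref{codim2}. The stratum of dimension two satisfies them at a general
point of each punctured line of $Y^1$, hence at every point by the action of
$\C^*$. Over the point $0$ they are automatic.
\end{proof}

Let $j:V\setminus\{o\}\to V$ be the inclusion, and write $\omega$ for dualizing
complexes.

\begin{lemma}\label{generic}
For a general hyperplane $H$, the set $U=V\setminus H$ is acyclic, and
\begin{equation}\label{rel}
H^*\big(V\setminus\{o\},\,V\cap H\big)=H^*_c\big(U;Rj_*\Z_{V\setminus\{o\}}\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Both statements hold for $H=H_\infty$, because $(Y,0)$ is homeomorphic to an open
cone over a compact polyhedron. Both concern the groups
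$H^*_c(\PP^N\setminus H;F)$, with $F=\omega_V$ and $F=Rj_*\Z_{V\setminus\{o\}}$
respectively. Away from $o$, these complexes have the same micro-support as
$\Z_V$.

Let $I=\{(x,H):x\in H\}$, with its projections $p$ to $\PP^N$ and $q$ to
$\check\PP^N$. The map $p$ is smooth and $q$ is proper. By the estimates for
micro-supports of inverse and direct images (\cite{KS}, 5.4.4 and 5.4.5), the
cohomology sheaves of $Rq_*p^{-1}F$ are locally constant on the set $\Omega$ of
non-characteristic hyperplanes which miss $o$. The groups
$H^*_c(\PP^N\setminus H;F)$ are, up to a shift, the stalks of the cone of the
restriction map from the constant complex $R\Gamma(\PP^N;F)$ to $Rq_*p^{-1}F$. So
they are locally constant on $\Omega$. The set $\Omega$ is Zariski open, hence
connected, and it contains $H_\infty$ by Lemma \ref{ss}.
\end{proof}

The next step is the classical parity argument for Lefschetz vanishing cycles.

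\begin{lemma}\label{dual}
The dual variety $V^\vee$ has codimension at least two in $\check\PP^N$.
\end{lemma}

\begin{proof}
Suppose that it is a hypersurface. Then a general tangent hyperplane $H_1$ is
tangent at a smooth point $x\ne o$ of $V$, and $V\cap H_1$ has an ordinary double
point at $x$. Let $H$ be a general hyperplane close to $H_1$. Near $x$, the surface
$V\cap H$ is smooth and contains a vanishing $2$-sphere $\delta$, of
self-intersection $-2$. The Thom class of a tubular neighbourhood of $\delta$
extends by zero to a class in $H^2(V\cap H)$ whose value on $\delta$ is $-2$. On
the other hand, $\delta$ bounds in a small ball of $V$ around $x$, so every class
in $H^2(V\setminus\{o\})$ vanishes on $\delta$. Thus the restriction
$H^2(V\setminus\{o\})\to H^2(V\cap H)$ is not onto. This contradicts \eqref{rel}.
\end{proof}

Fix an algebraic Whitney stratification of $V$ in which $\{o\}$ is a stratum.
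Choose a general hyperplane $H$ and a general hyperplane $H_0$ through $o$. They
span a general pencil, which misses $V^\vee$ by Lemma \ref{dual}. The hyperplane
$H$ and the axis $H\cap H_0$ are transversal to the strata, and $H_0$ is
transversal to the strata other than $\{o\}$. Put
\[
U=V\setminus H,\qquad U'=U\cap H_0 .
\]

\begin{lemma}\label{section}
The surface $U'$ is acyclic, and the natural map
$H^{BM}_*(U')\to H_*(U',U'\setminus\{o\})$ from Borel--Moore homology is an
isomorphism.
\end{lemma}

\begin{proof}
Let $\ell:U\to\C$ be the quotient of an equation of $H_0$ by an equation of $H$.
Let $F$ be either $\Z_U$ or $j_!\,\omega_{U\setminus\{o\}}$. Blowing up the axis
compactifies the fibres of $\ell$. Since the axis is transversal to the strata,
the compactified family is stratified locally trivial over $\C$ near the added
points. Hence the stalk of $R\ell_*F$ at $c$ is $R\Gamma(\ell^{-1}(c);F)$, and its
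vanishing cycles at $c$ are $R\Gamma(\ell^{-1}(c);\phi_{\ell-c}F)$.

For $c\ne0$, the hyperplane $\ell=c$ does not belong to $V^\vee$. It does not
contain $o$, so it is not a limit of tangent hyperplanes to a cone. By Lemma
\ref{ss} it is non-characteristic, and so $\phi_{\ell-c}F=0$. Thus $R\ell_*F$ is
locally constant on $\C^*$, and its cohomology on $\C$ is its stalk at $0$:
\[
H^*(U;F)\simeq H^*(U';F).
\]
For $F=\Z_U$, Lemma \ref{generic} now shows that $U'$ is acyclic. For
$F=j_!\,\omega_{U\setminus\{o\}}$, the left-hand side vanishes, by \eqref{rel} and Verdier duality. By transversality of $H_0$, the restriction of this
$F$ to $U'$ is the extension by zero of $\omega_{U'\setminus\{o\}}[2]$. Hence
$R\Gamma(U';\omega_{U'})$ maps isomorphically to the stalk of $\omega_{U'}$ at
$o$. This is the second statement.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
Let $\Sigma_o$ be the link of $U'$ at $o$, and $\Sigma_\infty$ its link at
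infinity. Lemma \ref{section} gives
\begin{equation}\label{links}
H_1(\Sigma_\infty)\simeq H_2^{BM}(U')\simeq H_2(U',U'\setminus\{o\})
\simeq H_1(\Sigma_o).
\end{equation}
We compute the torsion at both ends.

By Bertini's theorem, $V\cap H\cap H_0$ is an irreducible curve of degree
$\deg V$. Since $H$ is transversal to the strata of $V\cap H_0$, the space
$\Sigma_\infty$ is the circle bundle of $\mathcal O(1)$ over this curve. It is
homeomorphic to the link of the cone over the curve. By Lemma \ref{gysin}, the
torsion of $H_1(\Sigma_\infty)$ has order $\deg V$.

In the original affine coordinates, $H_0$ is a general linear hyperplane, and
$\Sigma_o$ is the link of $Y\cap H_0$ at $0$. Take a Whitney stratification of
$\cY^0$ which satisfies Thom's condition for the function $s$ and in which $C_0$
is a union of strata. Away from $0$, the hyperplane $H_0$ is transversal to the
strata in $C_0$. So at each point of $(C_0\cap H_0)\setminus\{0\}$, the Milnor
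fibre of $s^{-1}(Y\cap H_0)$ has the homotopy type of the Milnor fibre of
$\cY^0$. It is acyclic, by Lemma \ref{twocones}. The nearby cycle complex of
$s^{-1}(Y\cap H_0)$ is therefore the constant sheaf on
$(C_0\cap H_0)\setminus\{0\}$.

The cohomology of this complex on $(C_0\cap H_0)\setminus\{0\}$ is that of a small
punctured neighbourhood of $0$ in $Y\cap H_0$ (this is the basic property of the
specialization to the tangent cone; see \cite{KS}, Theorem 4.2.3). So $\Sigma_o$
has the cohomology of the link of $C_0\cap H_0$. The latter cone is irreducible,
of dimension two and of degree $\deg C_0=\mult_oV$. By Lemma \ref{gysin}, the
torsion of $H_1(\Sigma_o)$ has order $\mult_oV$.

Now \eqref{links} gives $\deg V=\mult_oV$, so $Y$ is a cone.
\end{proof}

\begin{remark}
Integer coefficients are necessary in the last step. The complement of a general
hyperplane section of the Veronese surface is $\Q$-acyclic and smooth. So it
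satisfies the conclusion of Lemma \ref{section} over $\Q$, for any choice of $o$,
although the Veronese surface is not a cone.
\end{remark}

\section{STRATIFICATION OF THE TOTAL SPACE}

If $X\setminus T$ is smooth, Theorem \ref{main} already says that the family is
Whitney equisingular. In general there are more strata, and we obtain them from
the filtration of Lemma \ref{filtration}.

\begin{theorem}\label{strat}
Let $X$ be a family of dimension $n\le3$ which satisfies {\rm (L)}, for instance a
bi-Lipschitz trivial family. Then a neighbourhood of $0$ in $X$ has an analytic
Whitney stratification in which $T$ is a stratum.
\end{theorem}

\begin{proof}
Take a Lipschitz stratification of $X$, and shrink $X$ so that $t$ is a submersion
on the strata outside $X_0$. At a point outside $X_0$, extend a real basis of the
tangent space of the stratum to Lipschitz vector fields tangent to the strata.
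Taking combinations with Lipschitz coefficients, we may assume that $dt$ is
constant on each of these fields. Their flows then map fibres to fibres. By Lemma
\ref{filtration}, the set $\bigcup_{t\ne0}X_t^i\times\{t\}$ is closed in
$X\setminus X_0$, and it is a union of connected strata there. So its closure
$\widehat X^i$ in $X$ is analytic. Let $W^i$ be the union of the components of
$\widehat X^i$ of dimension $i+1$, and put
\[
S^i=\widehat X^i\setminus\widehat X^{i-1},\qquad 0\le i\le n .
\]

We shall use the following property of every point $p=(x,t_0)$ of $X$ near $0$.
\begin{enumerate}
\item[$(*)$] There are $t_k\to t_0$ with $t_k\ne t_0$, and uniform equivalences
$g_k$ from $(X_{t_0},x)$ to $(X_{t_k},g_k(x))$, which converge to the identity.
\end{enumerate}
For $t_0\ne0$ they are given by the above flows. For $t_0=0$, we may assume by
Lemma \ref{limit} that the maps $h_k$ of (L) converge to a bi-Lipschitz
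homeomorphism $h$ between neighbourhoods of $0$ in $X_0$, and we take
$g_k=h_k\circ h^{-1}$.

The maps $g_k$ preserve the filtrations of the fibres. Passing to the limit, we
see that the fibre of $\widehat X^i$ over $t=0$ is $X_0^i$. In the same way, the
fibre of $W^i$ over every $t$ is the union of the $i$-dimensional components of
$X_t^i$. In particular, the fibres of $W^i$ are preserved by all bi-Lipschitz
homeomorphisms between open subsets of fibres of $X$.

Let $p=(x,t_0)\in S^i$. Near $p$ we have $S^i=W^i$, and the fibre $X^i_{t_0}$ is
smooth. By $(*)$ and Remark \ref{reduced}, the divisor $t=t_0$ of $W^i$ is this
smooth fibre with multiplicity one. Hence $\mult_pW^i=1$. So $S^i$ is smooth at
$p$, and $t$ is a submersion on it.

Let $(\gamma(t),t)$ be any holomorphic section of $S^i$ through $p$. The points
$g_k^{-1}(\gamma(t_k))$ belong to $X^i_{t_0}$ and tend to $x$, and $X_{t_0}$ is
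homogeneous along $X_{t_0}^i$ at $x$. So there are uniform equivalences from
$(X_{t_0},x)$ to $(X_{t_k},\gamma(t_k))$. Suppose that $p\in W^m$ for some $m>i$.
These equivalences preserve the fibres of $W^m$. Hence the section lies in $W^m$,
and the family $W^m_t-\gamma(t)$ satisfies (L) at $t_0$. By Theorems \ref{main}
and \ref{teis}, $M(W^m,\cdot)$ is constant along the section near $p$.

Any two nearby points of $S^i$ are joined by a chain of two sections. Therefore a
connected component of $S^i$ which meets $W^m$ is contained in $W^m$, and
$M(W^m,\cdot)$ is constant on it. By Theorem \ref{teis}, the pairs $(S^m,S^i)$
satisfy the Whitney conditions. So the connected components of the $S^i$ form a
Whitney stratification.

Finally, let $0\in S^i$. Since $h_k(0)=0$, the points $(0,t_k)$ belong to
$\widehat X^i$, so $T\subset S^i$ near $0$. Splitting $S^i$ into $T$ and
$S^i\setminus T$ preserves the Whitney conditions.
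\end{proof}

\begin{corollary}
In a bi-Lipschitz trivial family of dimension at most three, the multiplicity of
$(X_t,0)$, all its polar multiplicities and its local Euler obstruction
$\Eu_{X_t}(0)$ are independent of $t$, for $t$ near $0$.
\end{corollary}

\begin{proof}
By Theorem \ref{strat}, the fibres $X_t$ are normal slices to the stratum $T$ of a
Whitney stratification. Their polar multiplicities at $0$ are therefore those of
$X$ at $(0,t)$, and these are constant along $T$ \cite{Te}. The local Euler
obstruction is their alternating sum \cite{LT}.
\end{proof}

Thus two germs of dimension three with different multiplicities, such as the
bi-Lipschitz equivalent cones of \cite{BFSV}, can never be joined by a chain of
bi-Lipschitz trivial analytic families.

\end{document}
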